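\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{Generic absoluteness for third order arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{Notation}{Notation}
\newtheorem*{Definition}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\MM}{\mathsf{MM}}
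\newcommand{\LR}{\mathsf{LR}}
\newcommand{\Ord}{\mathrm{Ord}}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{abstract}
Given large cardinals, $\MM^{++}$ makes the theory of $H_{\omega_2}$ invariant under forcing. We show that the same invariance can be achieved together with $\CH$, and that together with $\MM^{++}$ it can be extended to $H_{\omega_3}$.

Specifically, if $\delta$ is supercompact and $\kappa>\delta$ is inaccessible, no preliminary forcing of size less than $\delta$ can change the theory which the Levy collapse $\Coll(\omega_1,{<}\kappa)$ gives to $L(\Ord^{\omega_1})$. If $\delta$ is extendible, the same holds for $\Coll(\omega_2,{<}\kappa)$ and $L(\Ord^{\omega_2})$ among the models of $\MM^{++}$. Hence resurrection axioms for the Levy collapse settle all of third order arithmetic modulo arbitrary set forcing. In the first case they also make every set of reals definable in third order arithmetic universally Baire.

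The proofs build on Poveda's recent discovery that a stationary tower extension at a supercompact cardinal can be simulated by closed forcing.
\end{abstract}

\maketitle

We assume that the reader knows forcing, supercompact cardinals, and the basics of the stationary tower as presented in \cite{Larson}.

In \cite{VialeII} Viale argues that set theory is tame at the level of $H_{\omega_2}$. Given large cardinals this structure has a canonical theory, which is the same in all generic extensions satisfying a strong form of Woodin's axiom $(*)$, and hence (by \cite{AS}) in all those satisfying $\MM^{++}$. That theory refutes $\CH$. Two questions suggest themselves. Is there a canonical theory of $H_{\omega_2}$ with $\CH$? Does the canonical theory given by $\MM^{++}$ extend to $H_{\omega_3}$? In both cases the structure at stake is $H_{\mathfrak c^+}$, that is, full third order arithmetic. We show that, as far as generic absoluteness is concerned, both answers are positive.

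\begin{Notation}
\leavevmode
\begin{itemize}
\item $\rho$ stands for $\omega_1$ or $\omega_2$, as computed in the model at hand.
\item $L(\Ord^\rho)$ is the least inner model of $\ZF$ containing all $\rho$-sequences of ordinals. It contains $H_{\rho^+}$.
\item For $\kappa$ inaccessible, $[\rho,\kappa]\varphi$ is the statement
\[
\Coll(\rho,{<}\kappa)\text{ forces that }L(\Ord^\rho)\models\varphi .
\]
By homogeneity exactly one of $[\rho,\kappa]\varphi$ and $[\rho,\kappa]\neg\varphi$ holds.
\item A \emph{$V$-sentence} is an $\in$-formula with parameters among the reals and the universally Baire sets of $V$. In a generic extension $V[g]$ a universally Baire parameter $A$ is read as its canonical extension $A^{V[g]}$.
\end{itemize}
\end{Notation}

These are the main results.

\begin{Theorem}\label{Thm:CH}
Let $\delta$ be supercompact and $\kappa>\delta$ be inaccessible. Let $V[g]$ be a generic extension by any poset in $V_\delta$. Then for every $V$-sentence $\varphi$
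\[
V\models[\omega_1,\kappa]\varphi\quad\text{if and only if}\quad V[g]\models[\omega_1,\kappa]\varphi .
\]
\end{Theorem}

\begin{Theorem}\label{Thm:MM}
Let $\delta$ be extendible and $\kappa>\delta$ be inaccessible. Let $V[g_1]$, $V[g_2]$ be generic extensions by any posets in $V_\delta$, both satisfying $\MM^{++}$. Then for every $V$-sentence $\varphi$
\[
V[g_1]\models[\omega_2,\kappa]\varphi\quad\text{if and only if}\quad V[g_2]\models[\omega_2,\kappa]\varphi .
\]
\end{Theorem}

The preliminary posets may add reals, destroy stationary sets, or collapse $\omega_1$. Their effect is erased by a forcing which leaves $H_\rho$ untouched. To turn this into axioms we use a resurrection principle, of the kind studied in \cite{HJ,AudV}.

\begin{Definition}
\emph{Levy resurrection at $\rho$}, denoted $\LR(\rho)$, is the following scheme: every club class of ordinals definable with parameters contains an inaccessible $\kappa$ such that $\Coll(\rho,{<}\kappa)$ forces $H_{\rho^+}^V\prec H_{\rho^+}$.
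\end{Definition}

$\LR(\omega_1)$ implies $\CH$, and even $\diamondsuit$. $\LR(\rho)$ is obtained by Levy collapsing a sufficiently reflecting inaccessible to $\rho^+$, and $\LR(\omega_2)$ is compatible with $\MM^{++}$ (see Remark~\ref{rmk:con}).

\begin{Theorem}\label{Thm:axioms}
\leavevmode
\begin{enumerate}
\item Assume there are class many supercompact cardinals. Then $H_{\omega_2}$ satisfies the same $V$-sentences in all set generic extensions of $V$ which model $\LR(\omega_1)$.
\item Assume there are class many extendible cardinals. Then $H_{\omega_3}$ satisfies the same $V$-sentences in all set generic extensions of $V$ which model $\MM^{++}+\LR(\omega_2)$.
\end{enumerate}
\end{Theorem}

The theory obtained with $\CH$ has the regularity and maximality properties one expects of a canonical theory.

\begin{Theorem}\label{Thm:reg}
Let $\delta$ be supercompact.
\begin{enumerate}
\item Let $\delta'>\delta$ be supercompact and $\kappa>\delta'$ be inaccessible. For every formula $\varphi(x)$ with real parameters, $\{r\in\mathbb R:[\omega_1,\kappa]\varphi(r)\}$ is universally Baire. Hence, if $\LR(\omega_1)$ holds, every set of reals definable in $H_{\omega_2}$ from real parameters is universally Baire, and so determined.
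\item $\Coll(\omega_1,\delta)$ forces every $\Sigma^2_2$-sentence with real parameters which can be forced together with $\CH$ by some poset.
\end{enumerate}
\end{Theorem}

Let us compare these results with earlier ones. Woodin proved that, given class many measurable Woodin cardinals, all generic extensions satisfying $\CH$ agree on $\Sigma^2_1$-sentences (see \cite{Larson}). By \cite{AbSh} this fails for $\Sigma^2_2$. Woodin also showed that the $\Sigma^2_2$-sentences forcible with $\CH$ can be forced simultaneously (see \cite{KLZ}), and asked whether a generic form of $\diamondsuit$ gives $\Sigma^2_2$-absoluteness \cite{WoodinICM}. Theorem~\ref{Thm:axioms}(1) shows that a stronger generic form of $\diamondsuit$ gives $\Sigma^2_n$-absoluteness for all $n$ at once. Resurrection axioms and category forcing axioms were known to give absoluteness with respect to the posets \emph{in the class which defines the axiom} \cite{AudV,AspV,VialeCat}. For $\LR(\rho)$ these would be the $\rho$-closed posets, while Theorem~\ref{Thm:axioms} deals with all posets. Finally, the Strong $\Omega$ Conjecture rules out axioms which settle the theory of $H_{\mathfrak c^+}$ in $\Omega$-logic (see \cite{KW}). There is no conflict with our results: $\Omega$-logic quantifies over rank initial segments of generic extensions, and we compare whole extensions.

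Our starting point is a recent theorem of Poveda \cite{Poveda}. He shows that, for $\delta$ supercompact, the closed forcing of small elementary submodels ordered by end-extension simulates the stationary tower of height $\delta$. He deduces Sealing from a supercompact cardinal and class many Woodin cardinals. His argument compares one model with its own tower extension. What we add is a way to amalgamate the tower extensions of two different models, so that the result is reached by closed forcing from \emph{both} generic ultrapowers. We prove all that we need from \cite{Poveda}.

The paper has two sections.
\begin{itemize}
\item Section~\ref{sec:towers} shows that a tower extension, even when followed by a suitable further forcing, is an increasing union of closed forcing extensions of the generic ultrapower.
\item Section~\ref{sec:main} states the amalgamation theorem, derives Theorems~\ref{Thm:CH}--\ref{Thm:reg} from it, and then proves it.
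\end{itemize}

Posets may be preorders. A poset is \emph{$\delta$-closed} if descending sequences of length less than $\delta$ have lower bounds. We write $j[X]$ for the pointwise image. We speak freely of generic filters over $V$. We often use that a model of $\ZFC$ between $N$ and a set generic extension $N[c]$ is a generic extension of $N$, of which $N[c]$ is in turn a generic extension.

\section{Stationary towers versus closed forcing}\label{sec:towers}

\subsection{The towers}

$P_\rho(Z)$ is the set of subsets of $Z$ of size less than $\rho$. For $Z\neq\emptyset$, a set $a\subseteq P_\rho(Z)$ is \emph{stationary} (in $Z$) if every $f:Z^{<\omega}\to Z$ has a closure point in $a$; in this case $Z=\bigcup a$. For $\gamma$ inaccessible, $\T^\rho_\gamma$ is the set of all such $a$ in $V_\gamma$. We let $b\leq a$ if $\bigcup a\subseteq\bigcup b$ and $X\cap\bigcup a\in a$ for all $X\in b$. Thus $\T^{\omega_1}_\gamma$ is the countable tower $\mathbb Q_{<\gamma}$ of \cite{Larson}. In $\T^{\omega_2}_\gamma$ we do \emph{not} require that $\omega_1\subseteq X$, so this forcing may collapse $\omega_1$.

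\begin{notation}
\leavevmode
\begin{itemize}
\item A \emph{layer} is a cardinal $\gamma$ which is $|V_{\gamma+\omega}|$-supercompact.
\item $Y$ \emph{end-extends} $X$ below $\gamma$ if $X\subseteq Y$ and $Y\cap V_\alpha=X\cap V_\alpha$ for all $\alpha\in X\cap\gamma$.
\item If $\mu=\lambda+\omega$ and $f:V_\mu^{<\omega}\to V_\mu$, the \emph{pieces} of $f$ are the sets $f\cap V_{\lambda+n}$ for $n<\omega$. They belong to $V_\mu$, and every $X\prec V_\mu$ containing them is closed under $f$.
\end{itemize}
\end{notation}

The next fact is due to Woodin. Since \cite[Ch.~2]{Larson} concentrates on the full and on the countable tower, we recall the argument.

\begin{fact}\label{fac:tower}
Let $\gamma<\gamma'$ be layers.
\begin{enumerate}
\item Let $k$ be $V$-generic for $\T^\rho_\gamma$ and $j:V\to M$ be the generic ultrapower. Then $\gamma$ is regular in $V[k]$, $M$ is transitive and closed under ${<}\gamma$-sequences in $V[k]$, $j(\rho)=\gamma$, and $j(\kappa)=\kappa$ for all inaccessible $\kappa>\gamma$. Each element of $M$ has the form $j(f)(j[V_\alpha])$ with $\alpha<\gamma$ and $\dom(f)=P_\rho(V_\alpha)$. A condition $a$ is in $k$ if and only if $j[\bigcup a]\in j(a)$.
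\item Each $a\in\T^\rho_\gamma$ has an extension in $\T^\rho_{\gamma'}$ which forces that the restriction of the generic filter to $V_\gamma$ is $V$-generic for $\T^\rho_\gamma$.
\item If $k\subseteq k'$ are $V$-generic for $\T^\rho_\gamma$ and $\T^\rho_{\gamma'}$, then $k=k'\cap V_\gamma$ and $H_\gamma^{V[k]}\prec H_{\gamma'}^{V[k']}$.
\item Let $\Gamma\subseteq\gamma$ be a stationary set of layers, $k$ be $V$-generic for $\T^\rho_\gamma$, and $x\in H_\gamma^{V[k]}$. Then for arbitrarily large $\beta\in\Gamma$, $k\cap V_\beta$ is $V$-generic for $\T^\rho_\beta$ and $x\in V[k\cap V_\beta]$.
\end{enumerate}
\end{fact}

\begin{proof}
Say that $X$ \emph{captures} $D\subseteq\T^\rho_\gamma$ if $X\cap\bigcup c\in c$ for some $c\in D\cap X$. Fix a predense $D$. Let $a$ be the set of $X\prec V_{\gamma+\omega}$ of size less than $\rho$ such that no $Y\prec V_{\gamma+\omega}$ of size less than $\rho$ end-extends $X$ below $\gamma$ and captures $D$. We check that $a$ is nonstationary. Otherwise let $i:V\to N$ witness that $\gamma$ is a layer. Then $a\in i(\T^\rho_\gamma)$, so $a$ is compatible with some $b\in i(D)$. In $N$ pick $Y\prec i(V_{\gamma+\omega})$ of size less than $\rho$, containing $b$ and all the maps $i\restriction V_{\gamma+n}$, with $Y\cap\bigcup b\in b$ and $X=Y\cap V_{\gamma+\omega}\in a$. Then $Y$ end-extends $i(X)=i[X]$ below $i(\gamma)$ and captures $i(D)$. This contradicts $i(X)\in i(a)$.

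So for each predense $D$ some $f_D$ has no closure point in the corresponding set $a$. Let $F(D,\vec x)=f_D(\vec x)$. Let $a_\gamma$ be the set of $X\prec V_{\gamma+\omega}$ of size less than $\rho$ which capture all predense sets in $X$. By a chain of length $\omega$ (if $\rho=\omega_1$) or $\omega_1$ (if $\rho=\omega_2$), each $X\prec V_{\gamma+\omega}$ of size less than $\rho$ containing the pieces of $F$ has an end-extension below $\gamma$ in $a_\gamma$. Hence $a_\gamma$ is stationary and compatible with each $a\in\T^\rho_\gamma$. By pressing down, $a_\gamma$ forces that the generic filter meets each predense subset of $\T^\rho_\gamma$. This proves (2).

For (1), let $a\in\T^\rho_\gamma$ and let $A_\xi$ for $\xi<\nu$ be maximal antichains, where $\nu<\gamma$. By the above, stationarily many $X\in P_\rho(V_\gamma)$ satisfy $X\cap\bigcup a\in a$ and capture each $A_\xi$ with $\xi\in X\cap\nu$ by a unique $c_\xi(X)$. As $\gamma$ is measurable, this stationary set reflects to a condition $b\leq a$ with $\bigcup b=V_\beta$ and $\nu<\beta<\gamma$. Then $b$ forces that the generic filter meets each $A_\xi$ inside $V_\beta$. So $\gamma$ remains regular. Moreover, if $c\in A_\xi$ forces that $f_{\xi,c}$ represents the $\xi$-th term of a given sequence, then below $b$ the sequence is recovered from the element represented by
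\[
X\mapsto\big\langle f_{\xi,c_\xi(X)}\big(X\cap\textstyle\bigcup c_\xi(X)\big):\xi\in X\cap\nu\big\rangle .
\]
This gives well-foundedness and closure. The last two sentences of (1) are \L o\'s's theorem and normality, and $j(\kappa)=\kappa$ follows by counting functions.

Each $j[\alpha]$ with $\alpha<\gamma$ has size less than $j(\rho)$ in $M$, so $j(\rho)\geq\gamma$. Thus $j(\rho)=\gamma$ if $\rho=\omega_1$. If $\rho=\omega_2$ we also need $j(\omega_1)<\gamma$. Given $a$, take a measurable $\nu<\gamma$ with $a\in V_\nu$. End-extending $\omega_1$ times by a normal measure on $\nu$, we get stationarily many $X\in P_{\omega_2}(V_{\nu+\omega})$ with $X\cap\bigcup a\in a$ and $|X\cap\nu|=\aleph_1$. This condition forces $j(\omega_1)\leq\nu$.

For (3), $k=k'\cap V_\gamma$ because the two towers agree on compatibility. The factor map from the ultrapower by $k$ to the ultrapower by $k'$ is elementary and sends $\gamma$ to $\gamma'$. It fixes each $\alpha<\gamma$, since $\alpha$ is represented by $X\mapsto\otp(X\cap\alpha)$. So it is the identity on $H_\gamma^{V[k]}$.

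For (4), code $x$ by a subset of some $\nu<\gamma$, and let $A_\xi$ be a maximal antichain deciding whether $\xi$ is in the code. For a club of $\beta<\gamma$, all the sets $A_\xi\cap V_\beta$ are predense in $\T^\rho_\gamma\cap V_\beta$. Now use (2) and density.
\end{proof}

\subsection{Closed limits}

\begin{definition}\label{def:limit}
Let $M\subseteq W$ be transitive class models of $\ZFC$ and $\delta$ be regular and uncountable in $W$. $W$ is a \emph{$\delta$-closed limit} of $M$ if there is an increasing sequence $\langle M_\mu:\mu\in I\rangle$ of inner models, definable in $W$ and indexed by a class of ordinals, such that:
\begin{enumerate}
\item $W=\bigcup_{\mu\in I}M_\mu$;
\item each $M_\mu$ is a generic extension of $M$, and of each earlier $M_\nu$, by a $\delta$-closed poset;
\item if $\kappa>\delta$ is inaccessible in $W$, then $I\cap\kappa$ is unbounded in $\kappa$, the posets in (2) have size less than $\kappa$ for $\mu<\kappa$, and each ${<}\kappa$-sequence of ordinals in $W$ belongs to some $M_\mu$ with $\mu<\kappa$.
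\end{enumerate}
\end{definition}

The Levy collapse does not distinguish a model from its closed limits. The proof is the familiar one for Solovay models. It uses the following absorption property (see \cite[\S14]{Cummings}): if $\lambda^{<\delta}=\lambda$ and $R$ is $\delta$-closed of size at most $\lambda$, then $R\times\Coll(\delta,\lambda)$ is forcing equivalent to $\Coll(\delta,\lambda)$. We use the notation $[\delta,\kappa]\varphi$ with the obvious meaning.

\begin{lemma}\label{lem:levy}
Let $W$ be a $\delta$-closed limit of $M$, $\kappa>\delta$ be inaccessible in $W$, and $x\in V_\kappa^M$. Then $M\models[\delta,\kappa]\varphi(x)$ if and only if $W\models[\delta,\kappa]\varphi(x)$.
\end{lemma}

\begin{proof}
$M$ and $W$ have the same ${<}\delta$-sequences of ordinals, hence the same $\Coll(\delta,{<}\kappa)$. Let $C$ be $W$-generic for this poset. We find in a further extension an $M$-generic $C'$ such that $M[C']$ and $W[C]$ have the same ${<}\kappa$-sequences of ordinals. These two models then have the same $L(\Ord^\delta)$, and the lemma follows by homogeneity.

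Make $\kappa$ countable. Choose increasing sequences $\mu_n\in I$ and $\lambda_n$, both cofinal in $\kappa$, such that $\lambda_n$ is in $W$ a strong limit cardinal of cofinality at least $\delta$, larger than the size of the poset $R_n$ which leads to $M_{\mu_n}$ from $M_{\mu_{n-1}}$ (from $M$, if $n=0$). Let $L_n$ be the part of $\Coll(\delta,{<}\kappa)$ with coordinates in $(\lambda_{n-1},\lambda_n]$ (in $[0,\lambda_0]$, if $n=0$). Let $N_{-1}=M$ and $N_n=M_{\mu_n}[C\restriction(\lambda_n+1)]$.

By the product lemma $N_n$ is a generic extension of $N_{n-1}$ by $R_n\times L_n$. In $N_{n-1}$ this poset is equivalent to $L_n$. So $N_n=N_{n-1}[C'_n]$ for some $N_{n-1}$-generic $C'_n\subseteq L_n$. The $C'_n$ combine into a filter $C'$ on $\Coll(\delta,{<}\kappa)$, which is $M$-generic by the $\kappa$-chain condition.

A ${<}\kappa$-sequence of ordinals in $M[C']$ lies in some $N_n\subseteq W[C]$. One in $W[C]$ has a name coded by a ${<}\kappa$-sequence of ordinals in $W$, so it lies in some $N_n\subseteq M[C']$.
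\end{proof}

\subsection{Tower extensions are closed limits of their ultrapowers}

We now describe the forcings which can follow the tower. They add a generic filter for some poset $\B\subseteq V_\delta$ by means of its initial segments.

\begin{definition}\label{def:system}
Let $\delta$ be supercompact. A \emph{$\delta$-system} is a sequence
\[
\mathfrak B=\langle(\B_\gamma,\cD_\gamma,\cS_\gamma):\gamma\in\Gamma\cup\{\delta\}\rangle,
\]
where $\Gamma\subseteq\delta$ is a set of inaccessible cardinals, such that:
\begin{itemize}
\item $\B_\delta\subseteq V_\delta$ is a poset and $\B_\gamma=\B_\delta\cap V_\gamma$;
\item $\cD_\gamma$ is a family of subsets of $\B_\gamma$, and $\cS_\gamma$ is a family of subsets of $\B_\gamma\times\gamma$, with $\cS_\gamma=\emptyset$ if $\rho=\omega_1$;
\item for arbitrarily large $\lambda$ there is $i:V\to N$ witnessing that $\delta$ is $\lambda$-supercompact, with $\delta\in i(\Gamma)$ and $i(\mathfrak B)(\delta)=\mathfrak B(\delta)$.
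\end{itemize}
\end{definition}

Note that $\Gamma$ is stationary. We regard a set $S$ of pairs $(p,\xi)$ as a name for a set of ordinals, and we write
\begin{align*}
S^k&=\{\xi:\exists p\in k\ (p,\xi)\in S\},\\
S^{X,s}&=\{\otp(X\cap\xi):\xi\in X\text{ and }\exists p\in s\ (p,\xi)\in S\}.
\end{align*}
Such a set of ordinals is called \emph{stationary} if its intersection with $\omega_1$ is.

\begin{definition}
In a generic extension where $\rho$ has become $\delta$, $Q(\mathfrak B)$ is the set of pairs $(\gamma,k)$ such that $\gamma\in\Gamma$, $k$ is a filter on $\B_\gamma$ meeting all sets in $\cD_\gamma$, and $S^k$ is stationary for all $S\in\cS_\gamma$. We let $(\gamma',k')\leq(\gamma,k)$ if $\gamma\leq\gamma'$ and $k'\cap V_\gamma=k$.

$Q(\mathfrak B)$ is \emph{tall} if it is nonempty and, for each unbounded $A\subseteq\Gamma$ in $V$, the pairs $(\gamma,k)$ with $\gamma\in A$ are dense in it.
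\end{definition}

$Q(\mathfrak B)$ is a tree, and it depends only on $\mathfrak B$ and on the $H_\delta$ of the extension. If it is tall, a generic branch $\cK$ is recovered from $K=\bigcup\{k:(\gamma,k)\in\cK\}$, as the set of conditions of the form $(\gamma,K\cap V_\gamma)$.

\begin{theorem}\label{thm:duality}
Let $\delta$ be supercompact, $\mathfrak B$ be a $\delta$-system, and $J$ be $V$-generic for $\T^\rho_\delta$ with ultrapower $j:V\to M$. Assume $Q=Q(\mathfrak B)$ is tall in $V[J]$, and let $\cK$ be $V[J]$-generic for $Q$. Then $V[J][\cK]$ is a $\delta$-closed limit of $M$.
\end{theorem}

\begin{proof}
Let $W=V[J][\cK]$, let $K$ be as above, and let $I$ be the class of ordinals $\lambda+\omega$ with $\lambda\geq\delta$. Fix $\mu\in I$.

In $V$, let $\Y_\mu$ be the set of pairs $(X,s)$ such that:
\begin{itemize}
\item $X\prec V_\mu$, $|X|<\rho$, and $\delta\in X$;
\item $s$ is a filter on $\B_\delta\cap X$ meeting all sets in $\cD_\delta\cap X$;
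\item $S^{X,s}$ is stationary for all $S\in\cS_\delta\cap X$.
\end{itemize}
Let $(X',s')\leq(X,s)$ if $X'$ end-extends $X$ below $\delta$ and $s'\cap X=s$. Without the second coordinates this is the poset of \cite{Poveda}. The coordinatewise union of a descending sequence of length less than $\rho$ is a lower bound for it, because the sets $S^{X,s}$ can only grow along the sequence. Hence $j(\Y_\mu)$ is $\delta$-closed in $M$. We show that $(j[V_\mu],j[K])$ is the union of an $M$-generic filter on $j(\Y_\mu)$.

Call $y\in V$ \emph{good} if $\delta\in y\prec V_\mu$, $|y|<\delta$, and there is $\gamma=\gamma_y\in\Gamma$ such that
\[
y\cap V_\delta=V_\gamma,\qquad \cD_\gamma=\{D\cap V_\gamma:D\in\cD_\delta\cap y\},\qquad \cS_\gamma=\{S\cap V_\gamma:S\in\cS_\delta\cap y\}.
\]

\begin{claim}\label{clm:good}
\leavevmode
\begin{enumerate}[(a)]
\item In $V$, let $u\subseteq V_\mu$ have size less than $\delta$ and $b\subseteq P_\rho(V_\mu)$ be stationary. Then there is a good $y\supseteq u$ such that $b\cap P_\rho(y)$ is stationary in $y$.
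\item The following holds for every generic $J$. If $y$ is good and $k\subseteq\B_{\gamma_y}$ is in $V[J]$, then $(j[y],j[k])\in j(\Y_\mu)$ if and only if $(\gamma_y,k)\in Q$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Take $i:V\to N$ as in Definition~\ref{def:system} with $\lambda\geq|V_\mu|$. In $N$ the set $i[V_\mu]$ is good for $i(\mathfrak B)$, with $\gamma=\delta$, and it includes $i(u)=i[u]$. Also $i(b)$ includes $\{i[X]:X\in b\}$, which is stationary in $i[V_\mu]$. Now use elementarity.

(b) Both $j[y]$ and $j[k]$ are in $M$ and have size less than $\delta=j(\rho)$ there, and $j[y]\prec j(V_\mu)$. The map $j$ is an isomorphism of $\B_{\gamma_y}$ onto $j(\B_\delta)\cap j[y]$. For $D\in\cD_\delta\cap y$, $j[k]$ meets $j(D)$ if and only if $k$ meets $D\cap V_{\gamma_y}$. For $S\in\cS_\delta\cap y$ we have $j(S)^{j[y],j[k]}=(S\cap V_{\gamma_y})^k$. Finally, if $\cS_\delta\neq\emptyset$ then $\delta=\omega_2^M$, so $M$ and $V[J]$ agree on stationarity.
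\end{proof}

By (a), for each $u\subseteq V_\mu$ in $V$ of size less than $\delta$, the set $\{\gamma_y:y\supseteq u\text{ is good}\}$ is unbounded in $\delta$. So, by tallness:
\begin{equation}\label{eq:tall}
\text{the conditions $(\gamma_y,k)$ with $y\supseteq u$ good are dense in $Q$.}
\end{equation}

\begin{claim}\label{clm:dense}
Let $D\in M$ be dense in $j(\Y_\mu)$ and $(\gamma_0,k)\in Q$. Then there are a good $y$ and $(\gamma_y,k')\leq(\gamma_0,k)$ in $Q$ such that $(j[y],j[k'])\in D$.
\end{claim}

\begin{proof}
Choose $\alpha<\delta$ and $F,f\in V$ with $D=j(F)(j[V_\alpha])$ and $j[k]=j(f)(j[V_\alpha])$. We may assume that all values of $F$ are dense subsets of $\Y_\mu$. Suppose the claim fails. Let $a\in J$ force that $F$, $f$ and $\gamma_0$ represent a counterexample in this way. Fix $\beta<\delta$ with $\alpha,\gamma_0,a\in V_\beta$. Call $(X,s)\in\Y_\mu$ \emph{relevant} if
\[
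\beta\in X,\qquad X\cap\textstyle\bigcup a\in a,\qquad s\cap V_{\gamma_0}=f(X\cap V_\alpha).
\]
An extension of a relevant condition is relevant and has the same $X\cap V_\alpha$. Let
\[
b=\{X:\text{for some $s$, $(X,s)$ is relevant and belongs to }F(X\cap V_\alpha)\}.
\]

We show that $b$ is stationary in $V_\mu$. Let $h:V_\mu^{<\omega}\to V_\mu$ be in $V$. By \eqref{eq:tall} there are a good $y$ containing $\beta$ and the pieces of $h$, and some $(\gamma_y,k')\leq(\gamma_0,k)$. In $M$ the pair $(j[y],j[k'])$ is a condition, it is relevant with respect to the $j$-images of the parameters, and $j[y]$ contains the pieces of $j(h)$. By elementarity there is in $V$ a relevant $(X_0,s_0)$ such that $X_0$ contains the pieces of $h$. Extend it to some $(X,s)\in F(X_0\cap V_\alpha)$. Then $X\in b$ and $X$ is closed under $h$.

By Claim~\ref{clm:good}(a), pick a good $y\ni\beta$ with $b\cap P_\rho(y)$ stationary in $y$. Let $\pi$ be the transitive collapse of $y$; it is the identity on $V_{\gamma_y}$. Then $b'=\{\pi[X]:X\in b\cap P_\rho(y)\}$ is a condition of $\T^\rho_\delta$ below $a$. Let $J'\ni b'$ be generic, with embedding $j'$. Then $j'[\pi[y]]\in j'(b')$, that is, $j'[y]\in j'(b)$. So there is $s$ with
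\[
(j'[y],s)\in j'(F)(j'[V_\alpha])\quad\text{and}\quad s\cap j'(V_{\gamma_0})=j'(f)(j'[V_\alpha]).
\]
Now $s=j'[k']$ for some $k'\subseteq\B_{\gamma_y}$, and $(\gamma_y,k')$ is a condition of $Q(\mathfrak B)$ in $V[J']$ by Claim~\ref{clm:good}(b). Thus $F$, $f$ and $\gamma_0$ do not represent a counterexample in $V[J']$. This contradicts $a\in J'$.
\end{proof}

In $W$ define
\[
G_\mu=\{(Y,s)\in j(\Y_\mu): j[V_\mu]\text{ end-extends $Y$ below $j(\delta)$, and }s=j[K]\cap Y\}.
\]

\begin{claim}\label{clm:generic}
$G_\mu$ is an $M$-generic filter, and $M_\mu=M[G_\mu]$ contains $V_\mu$, $J$ and $\cK$.
\end{claim}

\begin{proof}
$G_\mu$ is upward closed. If $y$ is good and $(\gamma_y,k)\in\cK$, then $t_y=(j[y],j[k])$ belongs to $G_\mu$. So $G_\mu$ meets every dense set in $M$, by Claim~\ref{clm:dense} and the genericity of $\cK$.

Let $(Y,s)\in G_\mu$. Write $Y=j(h)(j[V_\alpha])$ with $h:P_\rho(V_\alpha)\to P_\rho(V_\mu)$, and let $u=\bigcup\ran(h)$. Then $|u|<\delta$ and $Y\subseteq j(u)\cap j[V_\mu]=j[u]$. Each $t_y$ with $y\supseteq u$ extends $(Y,s)$. By \eqref{eq:tall} there are such $t_y$ for every $u\in V$ of size less than $\delta$. Hence $G_\mu$ is directed, and its coordinatewise union is $(j[V_\mu],j[K])$.

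Collapsing $j[V_\mu]$, we find $V_\mu$ and $j\restriction V_\mu$ in $M_\mu$. From these we get $J=\{a:j[\bigcup a]\in j(a)\}$ and $K$. Since $\mathfrak B\in V_\mu$ and $H_\delta^{V[J]}=H_\delta^M$, we also get $Q$ and $\cK$.
\end{proof}

\begin{claim}
For $\mu<\mu'$ in $I$, $M_{\mu'}$ is a generic extension of $M_\mu$ by a $\delta$-closed subposet of $j(\Y_{\mu'})$.
\end{claim}

\begin{proof}
On the open set of $(X,s)\in\Y_{\mu'}$ with $\mu\in X$, define $\Pi(X,s)=(X\cap V_\mu,s)\in\Y_\mu$. This map is order preserving. We check that it is a projection, as in \cite[Lemma 2.6]{Poveda}. Let $(X_0,s_0)\leq\Pi(X,s)$ and put
\[
X'=\{h(x):h\in X\text{ is a function and }x\in X_0\cap\dom(h)\}.
\]
Then $X\cup X_0\subseteq X'$. Write $\mu'=\lambda'+\omega$. For each $n$, $X$ contains the functions on $V_\mu$ needed to choose witnesses in $V_{\lambda'+n}$. So $X'\prec V_{\mu'}$ by the Tarski--Vaught test. Write $\mu=\lambda+\omega$. If $h(x)\in X'\cap V_\mu$, then $(x,h(x))\in h\cap V_{\lambda+n}$ for some $n$, and $h\cap V_{\lambda+n}\in X\cap V_\mu\subseteq X_0$. So $X'\cap V_\mu=X_0$. Therefore $(X',s_0)$ is a condition below $(X,s)$, and $\Pi(X',s_0)=(X_0,s_0)$.

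$G_{\mu'}$ meets the domain of $j(\Pi)$, and $j(\Pi)$ maps it into $G_\mu$. So $M_{\mu'}$ is a generic extension of $M_\mu$ by $R=\{t:j(\Pi)(t)\in G_\mu\}$. A descending sequence in $R$ of length less than $\delta$ which lies in $M_\mu$ lies in $M$. Its coordinatewise union is a condition, and it is in $R$ by the definition of $G_\mu$.
\end{proof}

Each element of $W$ has a name in some $V_\mu$, so $W=\bigcup_\mu M_\mu$ by Claim~\ref{clm:generic}. It remains to verify Definition~\ref{def:limit}(3). Let $\kappa>\delta$ be inaccessible. As $j(\kappa)=\kappa$, the posets $j(\Y_\mu)$ with $\mu<\kappa$ have size less than $\kappa$. Let $\langle\xi_\iota:\iota<\eta\rangle\in W$ with $\eta<\kappa$. Write $\xi_\iota=j(f_\iota)(z_\iota)$ with $z_\iota\in j(V_\delta)$. Since $W$ is an extension of $V$ by a poset of size less than $\kappa$, some $E\in V$ of size less than $\kappa$ contains all the $f_\iota$. Then
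\[
\{f(z):f\in j(E),\ z\in j(V_\delta)\cap\dom(f)\}
\]
is a set in $M$, of size less than $\kappa$ there, which contains all the $\xi_\iota$. Using an enumeration of it in $M$, the sequence is coded by a bounded subset of $\kappa$. This subset has a name in $V_\kappa$, so it belongs to $M_\mu$ for some $\mu<\kappa$.
\end{proof}

For the trivial system (a one-element poset, and $\cD_\gamma=\cS_\gamma=\emptyset$) we obtain a form of the technical theorem of \cite{Poveda}.

\begin{corollary}\label{cor:poveda}
Let $\delta$ be supercompact and $J$ be $V$-generic for $\T^\rho_\delta$ with ultrapower $M$. Then $V[J]$ is a $\delta$-closed limit of $M$.
\end{corollary}

\section{Closed forcing versus generic absoluteness for the theories of \texorpdfstring{$H_{\aleph_2}$}{H(aleph 2)} and \texorpdfstring{$H_{\aleph_3}$}{H(aleph 3)}}\label{sec:main}

Here is the plan. We are given two generic extensions $V[g_1]$ and $V[g_2]$, each with its own tower of height $\delta$. We show that the two towers can produce the same $H_\delta$. Over this common $H_\delta$ we then choose generics $J_1$, $J_2$ for the two towers by initial segments, in a mutually generic way. From the point of view of either side, the other generic is added by a forcing to which Theorem~\ref{thm:duality} applies. The outcome is the following amalgamation theorem.

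\begin{theorem}\label{thm:key}
Let $P_1,P_2\in V_\delta$ be posets. Assume one of the following:
\begin{description}
\item[Case I] $\rho=\omega_1$ and $\delta$ is supercompact.
\item[Case II] $\rho=\omega_2$, $\delta$ is extendible, and both $P_1$ and $P_2$ force $\MM^{++}$.
\end{description}
Then there is a generic extension $W$ of $V$, by a poset in $V_{\delta+\omega}$, which contains for $i=1,2$ a $V$-generic $g_i\subseteq P_i$ and a $V[g_i]$-generic $J_i\subseteq(\T^\rho_\delta)^{V[g_i]}$ with the following property: if $j_i:V[g_i]\to M_i$ are the generic ultrapowers, then $W$ is a $\delta$-closed limit of both $M_1$ and $M_2$.
\end{theorem}

\subsection{Proofs of Theorems \ref{Thm:CH}--\ref{Thm:reg}}

We first derive the main results from Theorem~\ref{thm:key}.

\begin{proof}[Proof of Theorems \ref{Thm:CH} and \ref{Thm:MM}]
Suppose one of them fails. Restricting to suitable conditions, we get $P_1,P_2\in V_\delta$ as in Case I or Case II, and a $V$-sentence $\varphi(\vec r,\vec A)$, such that $P_1$ forces $[\rho,\kappa]\varphi$ and $P_2$ forces $[\rho,\kappa]\neg\varphi$. Apply Theorem~\ref{thm:key}.

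The map $j_i$ fixes $\kappa$ and the reals $\vec r$, and it sends $\rho^{V[g_i]}$ to $\delta$. We check that $j_i(A^{V[g_i]})=A^W$ for each universally Baire $A\in V$. Let $T,T'\in V$ be trees projecting in $W$ to $A^W$ and its complement. Then $p[T]\subseteq p[j_i(T)]$ and $p[T']\subseteq p[j_i(T')]$, while $p[j_i(T)]$ and $p[j_i(T')]$ are disjoint. As $M_i$ contains all reals of $W$, the equality follows.

So $M_1\models[\delta,\kappa]\varphi(\vec r,\vec A^W)$ and $M_2\models[\delta,\kappa]\neg\varphi(\vec r,\vec A^W)$. By Lemma~\ref{lem:levy} both statements hold in $W$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:axioms}]
Let $V[g_1]$ and $V[g_2]$ satisfy the axioms in question, and let $\varphi$ be a $V$-sentence. Its parameters are in $H_{\rho^+}^{V[g_i]}$, since $\LR(\rho)$ implies $2^{\aleph_0}\leq\rho$.

If $\kappa$ is inaccessible and $C\subseteq\Coll(\rho,{<}\kappa)$ is generic, then $H_{\rho^+}^{V[C]}=V_\kappa[C]$. So the forcing relation gives a formula $\varphi^*$, independent of $\kappa$, such that $\ZFC$ proves: for all inaccessible $\kappa$, $[\rho,\kappa]\varphi^{H_{\rho^+}}$ holds if and only if $V_\kappa\models\varphi^*$. In $V[g_i]$ let $E_i$ be a definable club class of $\kappa$ such that $\varphi^*$ is absolute between $V[g_i]_\kappa$ and $V[g_i]$. Applying $\LR(\rho)$ to $E_i$ we get
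\[
H_{\rho^+}^{V[g_i]}\models\varphi\quad\text{if and only if}\quad V[g_i]\models\varphi^* .
\]
Each $E_i$ includes a club class definable in $V$, and $V$ is definable with parameters in $V[g_1]$ (Laver \cite{Laver}, Woodin). So, by $\LR(\rho)$, there is an inaccessible $\kappa\in E_1\cap E_2$ above a supercompact (respectively extendible) $\delta$ such that $V_\delta$ contains both posets. By Theorem~\ref{Thm:CH} (respectively Theorem~\ref{Thm:MM}), $V[g_1]_\kappa$ and $V[g_2]_\kappa$ agree on $\varphi^*$. Hence so do $V[g_1]$ and $V[g_2]$.
\end{proof}

\begin{remark}\label{rmk:con}
Let $\theta$ be Mahlo and $\kappa_0<\theta$ be inaccessible with $V_{\kappa_0}\prec V_\theta$. Then $\Coll(\rho,{<}\kappa_0)$ forces $\LR(\rho)$ over $V_\theta$. Indeed, stationarily many $\kappa<\theta$ are inaccessible with $V_{\kappa_0}\prec V_\kappa$, and for these $V_{\kappa_0}[C\restriction\kappa_0]\prec V_\kappa[C]$ whenever $C\subseteq\Coll(\rho,{<}\kappa)$ is generic. The large cardinals of $V_\theta$ above $\kappa_0$ are preserved. For $\rho=\omega_2$ the collapse is ${<}\omega_2$-directed closed, so it also preserves $\MM^{++}$ \cite{LarsonSep,Cox}.
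\end{remark}

\begin{proof}[Proof of Theorem \ref{Thm:reg}]
(1) We use Woodin's tree production lemma \cite[Theorem 4.2]{Steel}. It says that, for $\delta$ Woodin, $\{r\in\mathbb R:\psi(r,z)\}$ is ${<}\delta$-universally Baire provided that:
\begin{itemize}
\item $V[G]$ and $V[G][H]$ agree on $\psi(r,z)$ for all reals $r\in V[G]$, whenever $G$ is generic for a poset of size less than $\delta$ and $H$ for one of size at most $\delta$;
\item $V[J]\models\psi(r,z)$ if and only if $M\models\psi(r,j(z))$ for all reals $r\in V[J]$, whenever $J$ is generic for $\T^{\omega_1}_\delta$ with ultrapower $j:V\to M$.
\end{itemize}
Let $\psi$ be $[\omega_1,\kappa]\varphi(r)$, with $z$ consisting of $\kappa$ and the real parameters. The first condition is Theorem~\ref{Thm:CH}, applied in $V[G]$ to $\delta'$. The second follows from Corollary~\ref{cor:poveda} and Lemma~\ref{lem:levy}. As $\delta$ is supercompact, ${<}\delta$-universally Baire sets are universally Baire and determined. For the last assertion take $\kappa>\delta'$ as given by $\LR(\omega_1)$.

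(2) Let $\varphi$ be $\exists A\subseteq\mathbb R\,\forall B\subseteq\mathbb R\ (H_{\omega_1},\in,A,B)\models\psi$. If $\CH$ holds, a witness $A$ for $\varphi$ remains one after any $\omega_1$-closed forcing. Otherwise a descending $\omega_1$-sequence of conditions would decide a counterexample $B$ together with Skolem functions for $\neg\psi$, and give a counterexample in the ground model.

Suppose $P_2$ forces $\varphi+\CH$. As $V_\delta\prec_{\Sigma_2}V$ we may assume $P_2\in V_\delta$. Apply Case I of Theorem~\ref{thm:key} with $P_1$ trivial. Then $M_2\models\varphi+\CH$. Each $B\in W$ lies in an $\omega_1$-closed extension of $M_2$, so $W\models\varphi+\CH$. Witnesses for $\varphi$ and for $\CH$ lie in some $\omega_1$-closed extension of $M_1$ contained in $W$. By the elementarity of $j_1$, some $\omega_1$-closed $R$ forces $\varphi+\CH$ over $V$, and again we may assume $R\in V_\delta$. Since $\Coll(\omega_1,\delta)$ is equivalent to $R\times\Coll(\omega_1,\delta)$, it forces $\varphi$.
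\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

We treat the two cases together.

\begin{definition}
Let $N\subseteq N'$ be transitive models. In Case II, $N$ is \emph{correct} in $N'$ if they have the same $\omega_1$ and every stationary subset of $\omega_1$ in $N$ is stationary in $N'$. In Case I, $N$ is always said to be correct in $N'$.
\end{definition}

Correctness is transitive. If $N$ is correct in $N''$ and $N\subseteq N'\subseteq N''$, then $N$ is correct in $N'$. If $k\subseteq k'$ are generic for the towers $\T^\rho$ at two layers, then by Fact~\ref{fac:tower} the ultrapower by $k$ is correct in $V[k]$, and $V[k]$ is correct in $V[k']$.

\subsubsection{Absorbing a forcing into the rest of the tower}

Under $\MM^{++}$ the tower on $P_{\omega_2}$ absorbs all stationary set preserving posets. This is due to Woodin \cite[Theorem 2.53]{WoodinBook}; see also \cite{VialeRev}. We need a version in which an initial segment of the generic for the tower has already been fixed. We use the following standard form of $\MM^{++}$, from the same sources:
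\begin{quote}
If $R$ preserves stationary subsets of $\omega_1$ and $\theta$ is large and regular, then any given element of $H_\theta$ is in the range of some elementary $e:\bar N\to H_\theta$, where $\bar N$ is transitive of size $\aleph_1$, $\omega_1\cup\{R\}\subseteq\ran(e)$, and there is an $\bar N$-generic $\bar h\subseteq e^{-1}(R)$ with $\bar N[\bar h]$ correct in $V$.
\end{quote}

\begin{lemma}\label{lem:absorb}
Let $\gamma<\gamma'$ be layers. In Case II assume that $\gamma$ is supercompact and that $\MM^{++}$ holds. Let $V[c]$ be a generic extension by a poset $\mathbb C\in V_{\gamma'}$. Let $k\in V[c]$ be $V$-generic for $\T^{\sigma}_\gamma$, where $\sigma\in\{\omega_1,\rho\}$, and assume that the ultrapower of $V$ by $k$ is correct in $V[c]$.

Then in some generic extension of $V[c]$ there is a $V$-generic $k'\subseteq\T^\rho_{\gamma'}$ such that $k\subseteq k'$, $c\in V[k']$, and $V[c]$ is correct in $V[k']$.
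\end{lemma}

\begin{proof}
Let $\dot k$ be a $\mathbb C$-name for a subset of $\T^\sigma_\gamma$ with $\dot k^c=k$. It suffices to prove the following for each $p\in c$:
\begin{itemize}
\item[$(\dagger)_p$] There are a $V$-generic $k'\subseteq\T^\rho_{\gamma'}$ and a $V$-generic $c^*\subseteq\mathbb C$ in $V[k']$ such that $p\in c^*$, $\dot k^{c^*}\subseteq k'$, and $V[c^*]$ is correct in $V[k']$.
\end{itemize}
Indeed $V[k']$ is then a generic extension of $V[c^*]$, so the conclusion of the lemma holds for $c^*$ and $\dot k^{c^*}$. Thus no $p\in c$ forces that the conclusion fails. Fix $p\in c$.

\smallskip
\emph{Case I.} $V[c]$ is a generic extension of $V[k]$ by a poset of size less than $\gamma'$. So some $a\in k$ forces that a poset of size less than $\gamma'$ adds a $V$-generic $c^*\ni p$ for which $\dot k^{c^*}$ is the generic filter on $\T^{\omega_1}_\gamma$. By Fact~\ref{fac:tower}(2), take a generic $k'\ni a$ such that $k'\cap V_\gamma$ is generic. Since $\gamma'=\omega_1^{V[k']}$, the model $V[k']$ contains a $V[k'\cap V_\gamma]$-generic filter for that poset. This gives $c^*$.

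\smallskip
\emph{Case II.} Fix $\lambda<\gamma'$ above $\gamma$, above the rank of $\mathbb C$, and above $|\mathbb C|^+$. Let $\mu=\lambda+\omega$. Let $\cS$ be the set of $S\subseteq\mathbb C\times\lambda$ which are forced to be interpreted as stationary subsets of the $\omega_1$ of the extension. Call $(X,s)$ \emph{suitable} if:
\begin{itemize}
\item $X\prec V_\mu$, and $s$ is a filter on $\mathbb C\cap X$ which contains $p$ and meets all dense subsets of $\mathbb C$ in $X$;
\item $S^{X,s}$ is stationary for all $S\in\cS\cap X$;
\item $X\cap\bigcup a\in a$ whenever $a\in X$ and some $q\in s$ forces $a\in\dot k$.
\end{itemize}
Let $b$ be the set of $X\in P_{\omega_2}(V_\mu)$ which occur in a suitable pair. We show that $b$ is stationary. Fix $f:V_\mu^{<\omega}\to V_\mu$ in $V$.

Let $j:V\to M$ be the ultrapower by $k$. Write $V[c]=V[k][h]$, with $h$ generic for a poset in $V[k]$. By Corollary~\ref{cor:poveda}, some generic extension $M_\nu\subseteq V[k]$ of $M$ contains this poset, a name for $c$, and $j\restriction V_\mu$. Then $M^*=M_\nu[h]$ is a set generic extension of $M$. As $M^*\subseteq V[c]$, $M$ is correct in $M^*$.

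In $M^*$ the pair $(j[V_\mu],j[c])$ is suitable with respect to the $j$-images of the parameters. For the second clause, $j(S)^{j[V_\mu],j[c]}=S^c$ is stationary in $V[c]$, hence in $M^*$. The third clause holds because $j[\bigcup a]\in j(a)$ for all $a\in k$. Also $j[V_\mu]$ is closed under $j(f)$. Hence in $M$ there is a stationary set preserving poset $R$ which forces the existence of a suitable pair whose first coordinate is closed under $j(f)$.

Apply $\MM^{++}$ in $M$ to $R$. We get $e:\bar N\to H_\theta^M$, with all the parameters in its range, and $\bar h$. In $\bar N[\bar h]$ there is such a pair $(\bar X,\bar s)$ for the $e$-preimages of the parameters. Then in $M$ the pair $(e[\bar X],e[\bar s])$ is suitable. The second clause holds because $e(S)^{e[\bar X],e[\bar s]}=S^{\bar X,\bar s}$ and $\bar N[\bar h]$ is correct in $M$. For the third, if $z=\bar X\cap\bigcup a\in a$, then $z\in\bar N$ has size at most $\aleph_1$ in $\bar N$; so $e[\bar X]\cap\bigcup e(a)=e[z]=e(z)\in e(a)$. Moreover $e[\bar X]$ has size at most $\aleph_1$ and is closed under $j(f)$. By the elementarity of $j$, some $X\in b$ is closed under $f$.

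So $b\in\T^{\omega_2}_{\gamma'}$. Let $k'\ni b$ be generic, with ultrapower $j':V\to M'$. Then $j'[V_\mu]\in j'(b)$, as witnessed by some $s\in M'$. Write $s=j'[c^*]$. By the first clause $c^*$ is $V$-generic and contains $p$. By the third, $\dot k^{c^*}\subseteq k'$. By the second, $S^{c^*}$ is stationary in $M'$, hence in $V[k']$, for all $S\in\cS$. Every stationary subset of $\omega_1$ in $V[c^*]$, including $\omega_1^{V[c^*]}$ itself, has this form. So $V[c^*]$ is correct in $V[k']$.
\end{proof}

\subsubsection{The two systems}

From now on $P_1,P_2,\delta$ are as in Theorem~\ref{thm:key}. Let $\Gamma$ be the set of $\gamma<\delta$ with $P_1,P_2\in V_\gamma$ which are layers (Case I), or supercompact (Case II). These cardinals and $\delta$ keep their properties after forcing with $P_i$. For $i=1,2$ and $\gamma\in\Gamma\cup\{\delta\}$ define in $V$:
\begin{itemize}
\item $\B^i_\gamma=P_i*\dot\T^\rho_\gamma$, using only $P_i$-names in $V_\gamma$;
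\item $\cD^i_\gamma$, the family of dense subsets of $\B^i_\gamma$;
\item $\cS^i_\gamma$, which is empty in Case I, and in Case II is the family of $S\subseteq\B^i_\gamma\times\gamma$ forced to be interpreted as stationary subsets of the $\omega_1$ of the extension.
\end{itemize}
Call the resulting sequences $\mathfrak B^1$ and $\mathfrak B^2$.

\begin{fact}
$\mathfrak B^1$ and $\mathfrak B^2$ are $\delta$-systems in $V$, and also in every extension of $V$ by $P_1$ or $P_2$.
\end{fact}

\begin{proof}
The triple at $\gamma$ is defined uniformly in $V_{\gamma+\omega}$ from $P_i$, and supercompactness embeddings lift to small extensions. So we only need, for large $\lambda$, a $\lambda$-supercompactness embedding which puts $\delta$ in the image of $\Gamma$. In Case I any such embedding works. In Case II, a cardinal $\gamma<\delta$ is supercompact if and only if it is so in $V_\delta$. Take $\eta>\lambda+\omega$ and $e:V_\eta\to V_{\eta'}$ with critical point $\delta$ and $e(\delta)>\eta$. As $\delta$ is supercompact in $V_{e(\delta)}$, we have $\delta\in e(\Gamma)$. The ultrapower by the normal measure on $P_\delta(\lambda)$ derived from $e$ is as required.
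\end{proof}

Let $K$ be $V$-generic for $\B^1_\delta$ or for $\B^2_\delta$. Unravelling the definitions, $Q(\mathfrak B^i)$ consists in $V[K]$ of the pairs $(\gamma,k)$ such that $\gamma\in\Gamma$, $k$ is $V$-generic for $\B^i_\gamma$, and $V[k]$ is correct in $V[K]$.

A $V$-generic $k\subseteq\B^i_\gamma$ consists of a generic $g\subseteq P_i$ and a generic for the tower of $V[g]$. Applying Lemma~\ref{lem:absorb} in $V[g]$ we therefore get:
\begin{itemize}
\item[(A)] Let $\gamma<\gamma'$ be in $\Gamma\cup\{\delta\}$, and let $V[c]$ be an extension by a poset in $V_{\gamma'}$. Let $k\in V[c]$ be $V$-generic for $\B^i_\gamma$, with $V[k]$ correct in $V[c]$. Then in some generic extension of $V[c]$ there is a $V$-generic $k'\subseteq\B^i_{\gamma'}$ such that $k\subseteq k'$, $c\in V[k']$, and $V[c]$ is correct in $V[k']$.
\end{itemize}

The next lemma says that the $H_\delta$ produced by one of the two towers is rich enough for the other.

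\begin{lemma}\label{lem:rich}
Let $K$ be $V$-generic for $\B^1_\delta$ and $i\in\{1,2\}$. In $V[K]$, let $(\gamma_0,k)\in Q(\mathfrak B^i)$, let $x$ be a bounded subset of $\delta$, and let $A\in V$ be an unbounded subset of $\Gamma$. Then there is $(\gamma',k')\leq(\gamma_0,k)$ in $Q(\mathfrak B^i)$ with $\gamma'\in A$ and $x\in V[k']$.
\end{lemma}

\begin{proof}
Write $K_\beta$ for $K\cap V_\beta$. By Fact~\ref{fac:tower}(4) there is $\beta\in\Gamma$ above $\gamma_0$ such that $K_\beta$ is generic and $k,x\in V[K_\beta]$. Fix $\B^1_\beta$-names for $k$ and $x$. Suppose the lemma fails, and let $p\in K$ force that it fails for $\gamma_0$, $A$ and the interpretations of these names by the restriction of the generic filter to $V_\beta$. Choose $\gamma\geq\beta$ in $\Gamma$ such that $K_\gamma$ is generic and contains $p$. Then choose $\gamma'>\gamma$ in $A$.

$V[k]$ is correct in $V[K]$, hence in $V[K_\gamma]$. By (A) for $\mathfrak B^i$ there is a $V$-generic $k'\subseteq\B^i_{\gamma'}$ with $k\subseteq k'$ and $K_\gamma\in V[k']$, such that $V[K_\gamma]$ is correct in $V[k']$. By (A) for $\mathfrak B^1$ there is a $V$-generic $K'\subseteq\B^1_\delta$ with $K_\gamma\subseteq K'$ and $k'\in V[K']$, such that $V[k']$ is correct in $V[K']$.

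By Fact~\ref{fac:tower}(3), $K'\cap V_\beta=K_\beta$ and $k'\cap V_{\gamma_0}=k$. So in $V[K']$ the two names are again interpreted as $k$ and $x$, and $(\gamma',k')$ is a condition as required. This contradicts $p\in K'$.
\end{proof}

\subsubsection{Building the amalgam}

\begin{lemma}\label{lem:amalgam}
Assume that for some $V$-generic $K\subseteq\B^1_\delta$ the tree $Q(\mathfrak B^2)$ is nonempty in $V[K]$. Then the conclusion of Theorem~\ref{thm:key} holds.
\end{lemma}

\begin{proof}
Let $H=H_\delta^{V[K]}$, and let $Q_i$ be $Q(\mathfrak B^i)$ as computed in $V[K]$. $Q_1$ is nonempty too: by Fact~\ref{fac:tower}(3) and (4) it contains $(\gamma,K\cap V_\gamma)$ for some $\gamma$. Let $\cK_1\times\cK_2$ be $V[K]$-generic for $Q_1\times Q_2$, and let $K_i=\bigcup\{k:(\gamma,k)\in\cK_i\}$.

\emph{$K_i$ is $V$-generic for $\B^i_\delta$.} It is a filter. Let $D\in V$ be dense. The set $A$ of $\gamma\in\Gamma$ such that $D\cap V_\gamma$ is dense in $\B^i_\gamma$ is unbounded. By Lemma~\ref{lem:rich} some $(\gamma,k)\in\cK_i$ has $\gamma\in A$, and then $k$ meets $D$. Write $K_i=g_i*J_i$.

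\emph{$H_\delta^{V[K_i]}=H$.} By Lemma~\ref{lem:rich}, each bounded subset of $\delta$ in $V[K]$ lies in $V[k]\subseteq V[K_i]$ for some $(\gamma,k)\in\cK_i$. By Fact~\ref{fac:tower}(4), each bounded subset of $\delta$ in $V[K_i]$ lies in $V[K_i\cap V_\gamma]\subseteq V[K]$ for some $\gamma<\delta$.

It follows that $Q_2$ is $Q(\mathfrak B^2)$ as computed in $V[K_1]=V[g_1][J_1]$. An unbounded subset of $\Gamma$ in $V[g_1]$ has an unbounded subset in $V$. So, by Lemma~\ref{lem:rich}, $Q_2$ is tall relative to the ground model $V[g_1]$. Moreover $\cK_2$ is generic for $Q_2$ over $V[K][\cK_1]$, hence over $V[K_1]$. By Theorem~\ref{thm:duality} applied in $V[g_1]$, $V[K_1][\cK_2]$ is a $\delta$-closed limit of $M_1$.

Symmetrically, $V[K_2][\cK_1]$ is a $\delta$-closed limit of $M_2$. These two models coincide, since each of them is the least model of $\ZFC$ which includes $V$ and contains $K_1$ and $K_2$. Call this model $W$. It is an extension of $V$ by $\B^1_\delta*\dot Q(\mathfrak B^2)$, and this poset can be taken in $V_{\delta+\omega}$.
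\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
We verify the assumption of Lemma~\ref{lem:amalgam}.

\emph{Case I.} Take any $\gamma\in\Gamma$ and any generic $K\subseteq\B^1_\delta$. Since $\delta=\omega_1^{V[K]}$, the family $\cD^2_\gamma$ is countable in $V[K]$. So $V[K]$ contains a $V$-generic filter on $\B^2_\gamma$.

\emph{Case II.} The difficulty is that the extensions by $P_1$ and $P_2$ need not agree on $\omega_1$ or on its stationary subsets. We use Case I to make them agree. Pick $\delta_0<\gamma$ in $\Gamma$. As $\delta_0$ is supercompact, Case I of the theorem applies to $P_1,P_2,\delta_0$. It gives a model $W^0$, which is an extension of $V$ by a poset in $V_\gamma$. This model contains generics $g_i\subseteq P_i$, and generics for the countable towers of height $\delta_0$ of the models $V[g_i]$, with ultrapowers $M^0_i$. Every club subset of $\omega_1$ in $W^0$ lies in an $\omega_1$-closed extension of $M^0_i$. So $M^0_1$ and $M^0_2$ are both correct in $W^0$, in the sense of Case II.

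Apply Lemma~\ref{lem:absorb} in $V[g_2]$, with $\sigma=\omega_1$, to the extension $W^0$. We get a $V$-generic $k\subseteq\B^2_\gamma$ such that $W^0\subseteq V[k]$ is correct in $V[k]$. Then $M^0_1$ is correct in $V[k]$. Apply Lemma~\ref{lem:absorb} in $V[g_1]$, with $\sigma=\omega_1$, to the extension $V[k]$. We get a $V$-generic $K\subseteq\B^1_\delta$ such that $k\in V[K]$ and $V[k]$ is correct in $V[K]$. Thus $(\gamma,k)\in Q(\mathfrak B^2)$ in $V[K]$.
\end{proof}

\subsection{Final remarks}

In \cite{VialeII} generic absoluteness for $H_{\omega_2}$ goes together with model completeness, in a signature with symbols for the $\Delta_0$-relations, the nonstationary ideal, and the universally Baire sets. The theories in Theorem~\ref{Thm:axioms} are not model complete in that signature. Since $2^{\aleph_0}\leq\rho$, each universally Baire predicate can be replaced by a parameter in $H_{\rho^+}$. Model completeness would then make every $\Sigma_1$-definable subset of $H_{\rho^+}$ also $\Pi_1$-definable with parameters, which diagonalization forbids. So it is model completeness, rather than generic absoluteness in the sense of Theorem~\ref{Thm:axioms}, which excludes $\CH$.

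Our arguments leave two questions open. The first is essentially Woodin's question in its original form. The second is what one would need to understand in order to pass from our results to $\Omega$-logic.

\begin{question}
Can $\Coll(\omega_1,\delta)$ be replaced by $\Coll(\omega_1,\mathbb R)$ in Theorem~\ref{Thm:reg}(2)?
\end{question}

\begin{question}
Is the theory which $\Coll(\omega_1,{<}\kappa)$ gives to $H_{\omega_2}$ the same for all inaccessible $\kappa$ such that $V_\kappa$ has class many supercompact cardinals?
\end{question}

\end{document}
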